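\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathrm G}
\newcommand{\Hg}{\mathrm H}
\newcommand{\X}{\mathrm X}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\Lb}{\mathcal L}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Dp}{\mathcal D'}
\newcommand{\Ep}{\mathcal E'}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ssupp}{\operatorname{sing\,supp}}

\begin{document}

\title[Invariant operators on symmetric spaces]{The solvability of invariant differential operators\\ on symmetric spaces}
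\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X=\G/\Hg$ be a symmetric space of an arbitrary real Lie group $\G$, and let $P$ be a non-zero $\G$-invariant differential operator on $\X$. We express the weighted norm $\|e^{\tau\varphi}Pu\|^2$ through a kernel on a slice. After a dilation of the slice, this kernel has a Gaussian limit as $\tau\to\infty$, and the limit is positive definite if $\varphi$ is strictly convex along geodesics. The result is a Carleman estimate for $P$. We deduce that $P$ is surjective, on smooth functions and on distributions, over every open set with a strictly convex exhaustion. In particular, every non-zero invariant differential operator on a symmetric space is locally solvable and has a local fundamental solution, on a neighborhood that does not depend on the operator.
\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

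Let $\G$ be a second countable real Lie group, $\sigma$ an involutive automorphism of $\G$, and $\Hg$ an open subgroup of the fixed point group $\G^\sigma$. Then $\X=\G/\Hg$ is a symmetric space, and the Lie algebra of $\G$ is the sum $\g=\h\oplus\q$ of the eigenspaces of $\sigma$ for the eigenvalues $1$ and $-1$. We make no other assumption. The group $\G$ need not be reductive, $\Hg$ need not be compact, and $\X$ need not carry an invariant metric or measure.

A continuous character $\chi:\Hg\to\C^\times$ defines a homogeneous line bundle $\Lb_\chi$ on $\X$. Its sections are the functions $u$ on $\G$ such that
\[
u(gh)=\chi(h)^{-1}u(g)\qquad(g\in\G,\ h\in\Hg)\,.
\]
By an \emph{invariant operator} we mean a differential operator from some $\Lb_\chi$ to some $\Lb_{\chi'}$ which commutes with left translations. The main case is $\chi=\chi'=1$. We allow line bundles because transposed operators act on densities.

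Choose linear coordinates $x_1,\dots,x_d$ on $\q$. An element $p$ of the symmetric algebra $S(\q_\C)$ is then a polynomial in $d$ variables. We write $p(\partial_x)$ for the corresponding constant coefficient operator on $\q$, $p^{(\alpha)}$ for the partial derivatives of $p$, and $\overline p$ for the polynomial with conjugate coefficients.

The geodesics of $\X$ are the curves $s\mapsto g\exp(sy)\Hg$, with $g\in\G$ and $y\in\q$. Let $\Omega\subseteq\X$ be open and let $\widetilde\Omega\subseteq\G$ be its preimage. A smooth real function $\varphi$ on $\Omega$ will also be viewed as a function on $\widetilde\Omega$. Its Hessian is the family of symmetric bilinear forms $B_g$ on $\q$ defined by
\begin{equation}\label{hessian}
B_g(y,y)=\frac{d^2}{ds^2}\varphi(g\exp(sy))\Big|_{s=0}\qquad(g\in\widetilde\Omega,\ y\in\q)\,.
\end{equation}
We call $\varphi$ \emph{strictly convex} if all the $B_g$ are positive definite. It is an \emph{exhaustion} of $\Omega$ if all the sets $\{\varphi\le c\}$ are compact. The next two lemmas are elementary, and are verified in Appendix \ref{appA}.

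\begin{lemma}\label{symbol}
Let $P$ be a non-zero invariant operator of order $m$ from $\Lb_\chi$ to $\Lb_{\chi'}$. There is a unique $p\in S(\q_\C)$ such that
\begin{equation}\label{Pp}
(Pu)(g)=p(\partial_x)\,u(g\exp x)\big|_{x=0}\qquad(g\in\G)\,.
\end{equation}
It has degree $m$, and $\Ad(h)p=\chi(h)\chi'(h)^{-1}p$ for $h\in\Hg$. The transpose ${}^tP$ is again a non-zero invariant operator.
\end{lemma}

\begin{lemma}\label{balls}
Every point of $\X$ has a basis of open neighborhoods which admit strictly convex exhaustions.
\end{lemma}

Fix a positive smooth density on $\X$ and a Hermitian metric on each line bundle, and let $\|\cdot\|$ be the resulting $L^2$ norm. These choices will affect only the values of constants. Our results are an estimate and an existence theorem derived from it.

\begin{thm}\label{carleman}
Let $P$ be a non-zero invariant operator of order $m$ on $\Lb_\chi$. Let $\varphi$ be strictly convex on an open set $\Omega\subseteq\X$, and let $K\subseteq\Omega$ be compact. There are constants $C$ and $\tau_0\ge1$ such that
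\begin{equation}\label{estimate}
\tau^{m/2}\,\|e^{\tau\varphi}u\|\le C\,\|e^{\tau\varphi}Pu\|
\end{equation}
for all $\tau\ge\tau_0$ and all smooth sections $u$ of $\Lb_\chi$ supported in $K$.
\end{thm}

\begin{thm}\label{onto}
Let $\Omega\subseteq\X$ be an open set with a strictly convex exhaustion, and let $P$ be a non-zero invariant operator from $\Lb_\chi$ to $\Lb_{\chi'}$. Then
\begin{enumerate}
\item[(a)] $P\,C^\infty(\Omega,\Lb_\chi)=C^\infty(\Omega,\Lb_{\chi'})$;
\item[(b)] $P\,\Dp(\Omega,\Lb_\chi)=\Dp(\Omega,\Lb_{\chi'})$;
\item[(c)] $P\,L^2(\Omega',\Lb_\chi)\supseteq L^2(\Omega',\Lb_{\chi'})$ for every open set $\Omega'$ relatively compact in $\Omega$.
\end{enumerate}
\end{thm}

Together with Lemma \ref{balls}, this gives the following statement.

\begin{corollary}\label{local}
Every non-zero invariant differential operator on a symmetric space is locally solvable. More precisely, each point has arbitrarily small neighborhoods on which all non-zero invariant operators are surjective, on smooth functions and on distributions. In particular all of them have fundamental solutions there.
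\end{corollary}

Local solvability is one of the basic questions about invariant operators; see \cite[Chapter II]{HelgasonBook} and \cite{RouviereBook}. When $\X$ is a vector space, Theorem \ref{onto} goes back to Ehrenpreis, Malgrange and H\"ormander; see \cite[Chapter X]{HormanderII}. On a Riemannian symmetric space of non-compact type, the squared distance to a point is a strictly convex exhaustion. There the surjectivity on $C^\infty(\X)$ and the existence of fundamental solutions are theorems of Helgason \cite{Helgason64,Helgason73}, and the surjectivity on $\Dp(\X)$ is due to Eguchi \cite{Eguchi}.

A Lie group is a symmetric space whose invariant operators are the bi-invariant ones. Their local solvability was proved for nilpotent groups in \cite{Rais}, for semisimple groups in \cite{Helgason73}, for solvable groups in \cite{DufloRais,Rouviere76}, and for all groups by Duflo \cite{Duflo}. Among these papers, \cite{Rouviere76} is the closest to ours, since it also rests on $L^2$ inequalities.

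For the remaining symmetric spaces the known results are partial. Rouvi\`ere \cite{Rouviere86,RouviereBook} obtained local solvability by the Kashiwara--Vergne method on the spaces he calls special, which include the solvable ones. Chang \cite{Chang}, extending \cite{RauchWigner}, proved the surjectivity of the Laplacian on non-compact semisimple symmetric spaces. On the same spaces, van den Ban and Schlichtkrull \cite{BanSchlichtkrull} established, for a large class of operators, the support property needed for global solvability. As far as we know, Corollary \ref{local} has remained open in general, and already for semisimple symmetric spaces of higher rank. Our proof uses neither harmonic analysis nor structure theory.

\begin{remark}\label{sharp}
Symmetry cannot be replaced by weak symmetry, or by the commutativity of the algebra of invariant operators. The Heisenberg group $\mathrm H_n=(\mathrm U_n\ltimes\mathrm H_n)/\mathrm U_n$ has both properties, and its Kohn Laplacian on functions is invariant but not locally solvable \cite{GKS}. Some hypothesis on $\Omega$ is needed in Theorem \ref{onto}, as the derivative on the circle shows. We do not claim that the fundamental solutions can be chosen $\Hg$-invariant.
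\end{remark}

Our argument resembles that of McKee, Pasquale and Przebinda \cite{MPP}. They restrict an invariant distribution to a slice transversal to the group orbits, and dilate the slice. The limit is a much simpler object, and its non-vanishing determines a wave front set. We treat the Hermitian form $u\mapsto\|e^{\tau\varphi}Pu\|^2$ in a similar way, with dilation parameter $t=\tau^{-1/2}$. In our case the limit is the Gaussian $e^{2B_g(x,y)}$, and its positivity determines the supports and the singular supports of solutions.

Two other ingredients are classical. When $\X$ is a vector space and $\varphi$ is quadratic, Proposition \ref{identity} below reduces to an identity of Tr\`eves \cite{Treves59}. The passage from the estimate to the existence theorem follows arguments of Malgrange and H\"ormander, which we reproduce in the form we need.

Sections \ref{slice}--\ref{integral} prepare the proof of Theorem \ref{carleman}, which is completed in section \ref{mainproof}. Theorem \ref{onto} is deduced in sections \ref{supports} and \ref{range}.

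\subsection*{List of symbols}
\begin{center}
\begin{tabular}{ll}
$B_g$ & the Hessian of $\varphi$, \eqref{hessian}\\
$n,\ k$ & maps from the slice to $\G$ and to $\Hg$, Lemma \ref{parallelogram}\\
$\Phi$ & the second difference of $\varphi$, \eqref{Phi}\\
$\Kk_t,\ c_{\alpha\gamma}$ & the kernel and its dilated Taylor coefficients, \eqref{kernel}, \eqref{coeff}\\
$F_\alpha$ & the weighted derivatives of $u$, \eqref{Falpha}\\
$\lambda,\ S_\varepsilon$ & left translation and regularization, Appendix \ref{appB}
\end{tabular}
\end{center}

\section{\textbf{A slice in the space of pairs of tangent vectors}}\label{slice}

A point $(g,x,y)\in\G\times\q\times\q$ determines a vertex $g\Hg\in\X$ and two neighbors, $g\exp(x)\Hg$ and $g\exp(y)\Hg$. The group $\G$ acts on the first factor from the left, and $\{1\}\times\q\times\q$ is a slice for this action.

In a vector space, three points can be completed to a parallelogram. The two neighbors can then be reached from the opposite vertex by the vectors $-y$ and $-x$. The same is true in $\X$, provided the frame at the opposite vertex is chosen correctly. By equivariance it is enough to see this on the slice.

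\begin{lemma}\label{parallelogram}
There are a neighborhood $V$ of $0$ in $\q\times\q$ and smooth maps $n:V\to\G$ and $k:V\to\Hg$, both equal to $1$ at $0$, such that
\begin{equation}\label{swap}
\exp x=n\exp(-y)\,k^{-1},\qquad \exp y=n\exp(-x)\,k\,,
\end{equation}
where $n=n(x,y)$ and $k=k(x,y)$. Moreover, $n=\exp\nu(x,y)$ with $\nu(x,y)\in\q$ and
\begin{equation}\label{nu}
\nu(x,y)=x+y+O\big((|x|+|y|)^3\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The map $(z,k)\mapsto\exp(z)k$ is a diffeomorphism from a neighborhood of $(0,1)$ in $\q\times\Hg$ onto a neighborhood of $1$ in $\G$. So for small $x$ and $y$ there are smooth $z=z(x,y)\in\q$ and $k=k(x,y)\in\Hg$ with
\[
\exp(-x)\exp(y)=\exp(z)\,k\,.
\]
Applying $\sigma$, we get
\begin{equation}\label{sigmaapplied}
\exp(x)\exp(-y)=\exp(-z)\,k\,.
\end{equation}
Put $n=\exp(x)\exp(z)\exp(x)$. Then
\begin{align*}
n\exp(-x)\,k&=\exp(x)\exp(z)\,k=\exp y\,,\\
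n\exp(-y)&=\exp(x)\exp(z)\exp(-z)\,k=\exp(x)\,k\,,
\end{align*}
which is \eqref{swap}.

Since $\sigma(n)=n^{-1}$, the logarithm $\nu$ of $n$ belongs to $\q$. By \eqref{sigmaapplied} we have $z(-x,-y)=-z(x,y)$, and hence $n(-x,-y)=n(x,y)^{-1}$. Thus $\nu$ is an odd function, and has no quadratic term. The linear term of $z$ is $y-x$, so that of $\nu$ is $x+y$.
\end{proof}

Geometrically, $g\Hg\mapsto n\,\sigma(g)\Hg$ is the symmetry of $\X$ at the midpoint of the two neighbors. This classical reflection also underlies the commutativity of the algebra of invariant operators; compare \cite{RouviereBook}. What matters below is that the opposite vertex is reached by a right translation, while $x$ and $y$ change only by a sign.

\begin{corollary}\label{product}
Set $\kappa(x,y)=\chi(k)/\overline{\chi(k)}$. For every section $u$ of $\Lb_\chi$,
\[
u(g\exp x)\,\overline{u(g\exp y)}=\kappa(x,y)\,u\big(gn\exp(-y)\big)\,\overline{u\big(gn\exp(-x)\big)}
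\qquad(g\in\G,\ (x,y)\in V)\,.
\]
\end{corollary}

\begin{proof}
Insert \eqref{swap} and use the equivariance of $u$.
\end{proof}

\section{\textbf{Limits of dilated kernels}}\label{limits}

In sections \ref{limits}--\ref{mainproof} we fix $P$, $\chi$, $\Omega$, $\varphi$ and $K$ as in Theorem \ref{carleman}. Let $\widetilde K\subseteq\G$ be the preimage of $K$. Choose $\beta\in C_c^\infty(\widetilde\Omega)$ such that
\begin{equation}\label{beta}
\beta\ge0,\qquad\text{and every coset $g\Hg\subseteq\widetilde K$ contains a point where $\beta>0$}\,.
\end{equation}
Let $E\subseteq\widetilde\Omega$ be a compact neighborhood of $\supp\beta$. We shrink $V$ to a ball so small that, for $(x,y)\in V$, the set $(\supp\beta)\,n$ is contained in $E$, and the sets $En^{-1}$, $E\exp(-x)$ and $E\exp(-y)$ are contained in $\widetilde\Omega$.

For $g\in E$, $(x,y)\in V$ and $t>0$ define
\begin{align}
\Phi(g,x,y)&=\varphi(gn^{-1})+\varphi(g)-\varphi(g\exp(-x))-\varphi(g\exp(-y))\,,\label{Phi}\\
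\Kk_t(g,x,y)&=\beta(gn^{-1})\,\kappa(x,y)\,\exp\big(2t^{-2}\Phi(g,x,y)\big)\,.\label{kernel}
\end{align}
Let $M_t(g,x,y)=(g,tx,ty)$ be the dilation of the slice.

\begin{proposition}\label{limit}
The function $M_t^*\Kk_t$ extends smoothly to $t=0$, and
\[
M_t^*\Kk_t(g,x,y)\ \underset{t\to0+}{\longrightarrow}\ \beta(g)\,e^{2B_g(x,y)}\,.
\]
\end{proposition}

\begin{proof}
Let $\varphi_g(x)=\varphi(g\exp x)$ for small $x\in\q$. By \eqref{hessian},
\[
\varphi_g(x)=\varphi_g(0)+\ell_g(x)+\tfrac12B_g(x,x)+O(|x|^3)\,,
\]
with $\ell_g$ linear. Since $n^{-1}=\exp(-\nu)$ and $\nu\in\q$,
\[
\Phi(g,x,y)=\varphi_g(-\nu(x,y))+\varphi_g(0)-\varphi_g(-x)-\varphi_g(-y)\,.
\]
By \eqref{nu}, the constant and linear terms cancel, and
\[
\Phi(g,x,y)=B_g(x,y)+O\big((|x|+|y|)^3\big)\,.
\]
Taylor's formula with integral remainder now shows that $t^{-2}\Phi(g,tx,ty)$ is a smooth function of $(g,x,y,t)$ up to $t=0$, where it equals $B_g(x,y)$. The other two factors of $M_t^*\Kk_t$ are smooth in all variables, and at $t=0$ they equal $\beta(g)$ and $1$.
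\end{proof}

For multi-indices $\alpha,\gamma$, denote the Taylor coefficients of the dilated kernel and of the Gaussian by
\begin{equation}\label{coeff}
c_{\alpha\gamma}(g,t)=\frac{t^{|\alpha|+|\gamma|}}{\alpha!\,\gamma!}\,\partial_x^\alpha\partial_y^\gamma\Kk_t(g,0,0)\,,\qquad
e_{\alpha\gamma}(g)=\frac1{\alpha!\,\gamma!}\,\partial_x^\alpha\partial_y^\gamma e^{2B_g(x,y)}\Big|_{x=y=0}\,.
\end{equation}
From now on all multi-indices have length at most $m$.

\begin{corollary}\label{positivity}
There are constants $c_0>0$ and $C_0$ such that
\[
\operatorname{Re}\sum_{\alpha,\gamma}c_{\alpha\gamma}(g,t)\,z_\gamma\overline{z_\alpha}\ \ge\ \big(c_0\,\beta(g)-C_0\,t\big)\sum_\alpha|z_\alpha|^2
\]
for all $g\in E$, $0<t\le1$ and $z_\alpha\in\C$.
\end{corollary}

\begin{proof}
By Proposition \ref{limit}, $c_{\alpha\gamma}(g,t)=\beta(g)e_{\alpha\gamma}(g)+O(t)$, uniformly for $g\in E$. Since $E$ is compact, it remains to check that each matrix $(e_{\alpha\gamma}(g))$ is positive definite.

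Let $\xi_1,\dots,\xi_d$ be $B_g$-orthonormal coordinates on $\q$. Then
\[
e^{2B_g(x,y)}=\sum_\mu\frac{2^{|\mu|}}{\mu!}\,\xi(x)^\mu\,\xi(y)^\mu\,,\qquad
\xi(x)^\mu=\sum_{|\alpha|=|\mu|}a_{\mu\alpha}x^\alpha\,,
\]
where the real matrix $(a_{\mu\alpha})$ is invertible in each degree. Therefore
\[
\sum_{\alpha,\gamma}e_{\alpha\gamma}(g)\,z_\gamma\overline{z_\alpha}
=\sum_{|\mu|\le m}\frac{2^{|\mu|}}{\mu!}\,\Big|\sum_{|\alpha|=|\mu|} a_{\mu\alpha}z_\alpha\Big|^2\,,
\]
and this is positive unless all the $z_\alpha$ vanish.
\end{proof}

\section{\textbf{An integral over the slice}}\label{integral}

\subsection{\textbf{The choice of measures}}
Let $dg$ be a \emph{right} invariant Haar measure on $\G$. If $v$ is a section of one of our line bundles and $w\geq 0$ is a function on $\X$, then integration along the fibers of $\G\to\X$ gives
\[
\int_\G\beta(g)\,w(g\Hg)\,|v(g)|^2\,dg=\int_\X b\,w\,|v|^2\,.
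\]
Here $b\ge0$ is a smooth function that depends on the bundle, but not on $v$ or $w$. By \eqref{beta}, it is positive on $K$. Hence
\begin{equation}\label{equivalent}
C^{-1}\|e^{\tau\varphi}v\|^2\le\int_\G\beta\,e^{2\tau\varphi}|v|^2\,dg\le C\,\|e^{\tau\varphi}v\|^2\qquad(\supp v\subseteq K)\,,
\end{equation}
with $C$ independent of $v$ and $\tau$.

The error term in Corollary \ref{positivity} does not carry the factor $\beta$. The next lemma will put it back.

\begin{lemma}\label{compare}
Let $A$ be a positive function on $\Hg$. There is a constant $C_1$ such that
\[
\int_Ef\,dg\le C_1\int_\G\beta f\,dg
\]
for every continuous $f\ge0$ on $\G$ which vanishes outside $\widetilde K$ and satisfies $f(gh)\le A(h)f(g)$ for all $g\in\G$ and $h\in\Hg$.
\end{lemma}

\begin{proof}
Let $W_\varepsilon=\{\beta>\varepsilon\}$. By \eqref{beta}, the open sets $W_\varepsilon h$, with $\varepsilon>0$ and $h\in\Hg$, cover $\widetilde K$. Finitely many of them cover the compact set $E\cap\widetilde K$. For each one, the right invariance of $dg$ gives
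\[
\int_{W_\varepsilon h}f(g)\,dg=\int_{W_\varepsilon}f(gh)\,dg\le\frac{A(h)}\varepsilon\int_\G\beta f\,dg\,.\qedhere
\]
\end{proof}

\subsection{\textbf{The integral as a Hermitian form}}
Let $u$ be a smooth section of $\Lb_\chi$ supported in $K$. Let $t>0$ and $\tau=t^{-2}$. Set $U=e^{2\tau\varphi}u$, which is again a section of $\Lb_\chi$ supported in $K$. With $p$ as in Lemma \ref{symbol}, define
\begin{equation}\label{Falpha}
F_\alpha(g)=t^{-|\alpha|}\,e^{-\tau\varphi(g)}\;\overline p^{\,(\alpha)}(\partial_x)\,U(g\exp(-x))\big|_{x=0}\,.
\end{equation}
These are smooth functions on $\widetilde\Omega$ which vanish outside $\widetilde K$. We extend them by zero to $\G$.

\begin{lemma}\label{covariance}
Let $f=\sum_\alpha|F_\alpha|^2$. There is a positive function $A$ on $\Hg$, independent of $u$ and $t$, such that $f(gh)\le A(h)f(g)$ for all $g\in\G$ and $h\in\Hg$.
\end{lemma}

\begin{proof}
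We have $U(gh\exp(-x))=\chi(h)^{-1}U(g\exp(-\Ad(h)x))$ and $\varphi(gh)=\varphi(g)$. So $\chi(h)F_\alpha(gh)$ is given by \eqref{Falpha} with $\overline p^{\,(\alpha)}$ replaced by $\Ad(h)(\overline p^{\,(\alpha)})$. By the chain rule, this polynomial is a linear combination of the derivatives of order $|\alpha|$ of $\Ad(h)\overline p$. By Lemma \ref{symbol}, $\Ad(h)\overline p$ is a multiple of $\overline p$. Hence
\[
F_\alpha(gh)=\sum_{|\gamma|=|\alpha|}r_{\alpha\gamma}(h)\,F_\gamma(g)\,.
\]
Since only indices of the same length occur, the coefficients $r_{\alpha\gamma}(h)$ do not involve $t$.
\end{proof}

\begin{proposition}\label{identity}
With the above notation,
\[
\int_\G\beta\,e^{2\tau\varphi}\,|Pu|^2\,dg=\int_E\ \sum_{\alpha,\gamma}c_{\alpha\gamma}(g,t)\,F_\gamma(g)\,\overline{F_\alpha(g)}\,dg\,.
\]
\end{proposition}

\begin{proof}
Consider the smooth function on the slice
\[
J(x,y)=\int_\G\beta(g)\,e^{2\tau\varphi(g)}\,u(g\exp x)\,\overline{u(g\exp y)}\,dg\qquad((x,y)\in V)\,.
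\]
By \eqref{Pp}, the left-hand side of the proposition is $p(\partial_x)\overline p(\partial_y)J(0,0)$.

Fix $(x,y)\in V$. Apply Corollary \ref{product} and replace $g$ by $gn^{-1}$. This preserves $dg$, so
\[
J(x,y)=\int_E\beta(gn^{-1})\,\kappa(x,y)\,e^{2\tau\varphi(gn^{-1})}\,u(g\exp(-y))\,\overline{u(g\exp(-x))}\,dg\,.
\]
By \eqref{Phi},
\[
e^{2\tau\varphi(gn^{-1})}=e^{2\tau\Phi(g,x,y)}\,e^{-2\tau\varphi(g)}\,e^{2\tau\varphi(g\exp(-y))}\,e^{2\tau\varphi(g\exp(-x))}\,.
\]
Therefore
\[
J(x,y)=\int_E\Kk_t(g,x,y)\,e^{-2\tau\varphi(g)}\,U(g\exp(-y))\,\overline{U(g\exp(-x))}\,dg\,.
\]
Now apply $p(\partial_x)\overline p(\partial_y)$ at $x=y=0$ under the integral sign, using the Leibniz rule
\[
p(\partial)(f_1f_2)=\sum_\alpha\frac1{\alpha!}\,\partial^\alpha f_1\cdot p^{(\alpha)}(\partial)f_2
\]
in each of the variables $x$ and $y$. The term with indices $\alpha,\gamma$ is the product of $e^{-2\tau\varphi(g)}$ and the three factors
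\begin{align*}
\frac1{\alpha!\,\gamma!}\,\partial_x^\alpha\partial_y^\gamma\Kk_t(g,0,0)&=t^{-|\alpha|-|\gamma|}\,c_{\alpha\gamma}(g,t)\,,\\
\overline p^{\,(\gamma)}(\partial_y)\,U(g\exp(-y))\big|_{y=0}&=t^{|\gamma|}\,e^{\tau\varphi(g)}\,F_\gamma(g)\,,\\
p^{(\alpha)}(\partial_x)\,\overline{U(g\exp(-x))}\big|_{x=0}&=t^{|\alpha|}\,e^{\tau\varphi(g)}\,\overline{F_\alpha(g)}\,.
\end{align*}
This product is $c_{\alpha\gamma}F_\gamma\overline{F_\alpha}$.
\end{proof}

\section{\textbf{Proof of the main estimate}}\label{mainproof}

\begin{proof}[Proof of Theorem \ref{carleman}]
Keep the notation of section \ref{integral}, and let $0<t\le1$. Proposition \ref{identity} and Corollary \ref{positivity} give
\[
\int_\G\beta\,e^{2\tau\varphi}|Pu|^2\,dg\ \ge\ c_0\int_\G\beta f\,dg-C_0\,t\int_Ef\,dg\,.
\]
By Lemmas \ref{covariance} and \ref{compare}, the last integral is at most $C_1\int_\G\beta f\,dg$, with $C_1$ independent of $u$ and $t$. So if $C_0C_1t\le c_0/2$, then
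\begin{equation}\label{lower}
\int_\G\beta\,e^{2\tau\varphi}|Pu|^2\,dg\ \ge\ \fr<![CDATA[]]>ac{c_0}2\sum_\alpha\int_\G\beta\,|F_\alpha|^2\,dg\,.
\end{equation}
Since $p$ has degree $m$, there is an $\alpha$ of length $m$ such that $\overline p^{\,(\alpha)}$ is a non-zero constant $a$. For this index,
\[
F_\alpha=a\,t^{-m}e^{-\tau\varphi}U=a\,\tau^{m/2}e^{\tau\varphi}u\,.
\]
We keep only this term in \eqref{lower} and apply \eqref{equivalent} to $u$ and to $Pu$. This yields \eqref{estimate}.
\end{proof}

\begin{remark}
Suppose $m\ge1$ and $\chi=\chi'$. Because of the factor $\tau^{m/2}$, the estimate \eqref{estimate} remains true, with larger $C$ and $\tau_0$, if a bounded measurable function is added to $P$.
\end{remark}

\section{\textbf{Supports and singular supports}}\label{supports}

Let $\Ep(\Omega)$ denote the space of compactly supported distribution sections over $\Omega$ of the line bundle at hand. Let $\lambda$ be the action of $\G$, and of its enveloping algebra $\mathcal U(\g)$, by left translations. We shall use the regularizing operators $S_\varepsilon$ of Lemma \ref{regularize}. They are averages of left translations, so they commute with every invariant operator.

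\begin{proposition}\label{convexity}
Let $Q$ be a non-zero invariant operator and let $\varphi$ be strictly convex on $\Omega$. Let $v\in\Ep(\Omega)$ be supported in a compact set $K$, and let $c\in\R$.
\begin{enumerate}
\item[(i)] If $Qv\in L^2$, then $v\in L^2$ and $\|v\|\le C_K\|Qv\|$, with $C_K$ independent of $v$.
\item[(ii)] If $\supp Qv\subseteq\{\varphi\le c\}$, then $\supp v\subseteq\{\varphi\le c\}$.
\item[(iii)] If $\ssupp Qv\subseteq\{\varphi\le c\}$, then $\ssupp v\subseteq\{\varphi\le c\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K'\subseteq\Omega$ be a compact neighborhood of $K$. For small $\varepsilon$ the section $S_\varepsilon v$ is smooth and supported in $K'$. We use Theorem \ref{carleman} for $Q$ and $K'$, and omit the factor $\tau^{m/2}\ge1$.

(i) With $\tau=\tau_0$ we get $\|S_\varepsilon v\|\le C\|S_\varepsilon Qv\|\le C'\|Qv\|$. Now let $\varepsilon\to0$.

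(ii) Let $\delta>0$. For small $\varepsilon$, the section $S_\varepsilon Qv$ is supported in $\{\varphi\le c+\delta\}$. Hence
\[
e^{\tau(c+2\delta)}\,\|S_\varepsilon v\|_{L^2(\{\varphi>c+2\delta\})}\le C\,e^{\tau(c+\delta)}\,\|S_\varepsilon Qv\|\qquad(\tau\ge\tau_0)\,.
\]
Letting $\tau\to\infty$, we see that $S_\varepsilon v$ vanishes on $\{\varphi>c+2\delta\}$. Then let $\varepsilon\to0$, and finally $\delta\to0$.

(iii) We take $\tau$ proportional to $\log(1/\varepsilon)$, as in \cite[Chapter VIII]{Hormander63}. Let $\delta>0$. Using a cutoff function, write $Qv=f_0+f_1$, where both terms are supported in $K$, the section $f_1$ is smooth, and $\supp f_0\subseteq\{\varphi\le c+\delta\}$.

Let $M$ be the exponent attached to $f_0$ in Lemma \ref{regularize}(b). It does not depend on the regularizing function. Let $b\ge c+3\delta$ be an upper bound for $\varphi$ on $K'$. Choose a number $R>0$, and then an integer $N$, such that
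\[
R\,\delta\ge M+1\,,\qquad N\ge R\,(b-c-3\delta)+1\,.
\]
Finally, choose the regularizing function as in Lemma \ref{regularize}(d) for this $N$.

Set $T_j=S_{2^{-j-1}}-S_{2^{-j}}$. For large $j$,
\[
\|T_jf_0\|\le C\,2^{Mj}\,,\qquad\supp T_jf_0\subseteq\{\varphi\le c+2\delta\}\,,\qquad\|T_jf_1\|\le C\,2^{-Nj}\,.
\]
We apply Theorem \ref{carleman} to $T_jv$, with $e^\tau=2^{Rj}$, and obtain
\[
2^{Rj(c+3\delta)}\,\|T_jv\|_{L^2(\{\varphi>c+3\delta\})}\le C\big(2^{Rj(c+2\delta)+Mj}+2^{Rjb-Nj}\big)\,.
\]
By the choice of $R$ and $N$, the norm on the left is $O(2^{-j})$. For large $j_0$ we have $v=S_{2^{-j_0}}v+\sum_{j\ge j_0}T_jv$ as distributions. Hence $v$ is square integrable on $\{\varphi>c+3\delta\}$.

For $a\in\mathcal U(\g)$, the distribution $\lambda(a)v$ satisfies the same hypothesis as $v$, because $Q\lambda(a)v=\lambda(a)Qv$. So it is also square integrable on that set. The vector fields defined by $\g$ span every tangent space of $\X$. By the Sobolev lemma, $v$ is smooth on $\{\varphi>c+3\delta\}$. Since $\delta$ was arbitrary, (iii) follows.
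\end{proof}

\section{\textbf{The range of $P$}}\label{range}

In this section we prove Theorem \ref{onto}. Let $\varphi$ be a strictly convex exhaustion of $\Omega$, and let $Q={}^tP$. By Lemma \ref{symbol}, Proposition \ref{convexity} applies to $Q$. We omit the line bundles from the notation. For an integer $j$, set $K_j=\{\varphi\le j\}$. These sets are compact, each lies in the interior of the next, and their union is $\Omega$.

\subsection{\textbf{Smooth sections}}
We use two theorems of Banach, \cite[Theorems 37.1 and 37.2]{TrevesBook}. A continuous linear map between Fr\'echet spaces is surjective if its transpose is injective and has weakly closed range. A subspace of the dual of a Fr\'echet space is weakly closed if its intersection with the polar of each neighborhood of zero is weakly closed. Since $C^\infty(\Omega)$ is separable, these polars are metrizable in the weak topology.

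By Proposition \ref{convexity}(i), $Q$ is injective on $\Ep(\Omega)$. Let $w_i=Qv_i$, with $v_i\in\Ep(\Omega)$, be a sequence which lies in one polar and converges weakly to $w$. Then all the $w_i$ are supported in one set $K_j$, and they are uniformly bounded by one $C^l$ norm. By Proposition \ref{convexity}(ii), the $v_i$ are also supported in $K_j$.

Take $a$, $\rho_1$ and $\rho_2$ as in Lemma \ref{parametrix} for this $l$, with supports so small that $(\supp\rho_s)K_j\subseteq K_{j+1}$ for $s=1,2$. The sections $Q\lambda(\rho_s)v_i=\lambda(\rho_s)w_i$ are bounded in $L^2$. By Proposition \ref{convexity}(i), so are the sections $\lambda(\rho_s)v_i$. After passing to a subsequence, we may assume that they converge weakly in $L^2$. Then
\[
v_i=\lambda(a)\lambda(\rho_1)v_i+\lambda(\rho_2)v_i
\]
converges to a distribution $v$ supported in $K_j$, and $Qv=w$. This proves part (a).

\subsection{\textbf{Distribution sections}}
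The argument is adapted from \cite[Section 10.7]{HormanderII}. Let $f\in\Dp(\Omega)$, and set $r(v)=|f(v)|+\|v\|$ for $v\in C_c^\infty(\Omega)$. It suffices to find a continuous seminorm $q$ on $C_c^\infty(\Omega)$ such that
\begin{equation}\label{seminorm}
r(v)\le q(Qv)\qquad(v\in C_c^\infty(\Omega))\,.
\end{equation}
Indeed, by the Hahn--Banach theorem the functional $Qv\mapsto f(v)$ then extends to a distribution $u$, and $Pu=f$.

Fix $j_0$ with $K_{j_0}=\emptyset$, and let $\varepsilon_j=2^{j_0-j}$. We shall construct continuous seminorms $q_j$, for $j\ge j_0$, such that
\begin{equation}\label{step}
r(v)\le q_j(Qv)\quad\text{if }\supp v\subseteq K_j\,,\qquad q_{j+1}=(1+\varepsilon_j)\,q_j+q_j'\,,
\end{equation}
where $q_j'$ is a seminorm that vanishes on the sections supported in $K_{j-1}$. The product $\prod(1+\varepsilon_j)$ converges. So the $q_j$ increase to a limit $q$, which on the sections supported in $K_i$ is a constant multiple of $q_{i+1}$. Hence $q$ is continuous and satisfies \eqref{seminorm}.

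Start with $q_{j_0}=0$, and suppose that $q_j$ has been found. Let $W=\Omega\setminus K_{j-1}$, and let $s_1\le s_2\le\dots$ be seminorms defining the topology of $C^\infty(W)$. We claim that $q_j'=Ns_N$ works for some $N$. If not, there are smooth sections $v_N$, supported in $K_{j+1}$, with
\begin{equation}\label{contra}
r(v_N)=1\,,\qquad(1+\varepsilon_j)\,q_j(Qv_N)+Ns_N(Qv_N)<1\,.
\end{equation}
In particular $\|v_N\|\le1$, and $Qv_N\to0$ in $C^\infty(W)$.

Consider the square integrable sections $v$ supported in $K_{j+1}$ such that $Qv$ is smooth on $W$. With the seminorms $\|v\|$ and $s_N(Qv)$, they form a Fr\'echet space. By Proposition \ref{convexity}(iii), each such $v$ is smooth on $W$. By the closed graph theorem, the restriction map from this space to $C^\infty(W)$ is continuous. So the $v_N$ are bounded in $C^\infty(W)$.

Passing to a subsequence, we may assume that the $v_N$ converge to some $v$, weakly in $L^2$ and in $C^\infty(W)$. Then $Qv=0$ on $W$, and Proposition \ref{convexity}(ii) shows that $v=0$ on $W$. Let $\eta$ be a smooth function supported in $K_j$ and equal to $1$ near $K_{j-1}$. Then $(1-\eta)v_N\to0$ in $C_c^\infty(\Omega)$. Using \eqref{step} for $\eta v_N$, and then \eqref{contra}, we get
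\[
1=r(\eta v_N)+o(1)\le q_j(Q(\eta v_N))+o(1)=q_j(Qv_N)+o(1)\le\frac1{1+\varepsilon_j}+o(1)\,.
\]
This is impossible. The claim follows, and with it part (b).

\subsection{\textbf{Square integrable sections}}
Let $f\in L^2(\Omega')$. By Proposition \ref{convexity}(i),
\[
|f(v)|\le C\,\|f\|\,\|Qv\|\qquad(v\in C_c^\infty(\Omega'))\,.
\]
So the functional $Qv\mapsto f(v)$ is represented by some $u\in L^2(\Omega')$, and $Pu=f$ on $\Omega'$. This proves part (c) and completes the proof of Theorem \ref{onto}.

\appendix

\section{\textbf{Invariant operators and convex neighborhoods}}\label{appA}

\subsection{\textbf{Proof of Lemma \ref{symbol}}}
The map $x\mapsto\exp(x)\Hg$ is a chart of $\X$ at the base point, and $u\mapsto u\circ\exp$ trivializes $\Lb_\chi$ over it. Hence $(Pu)(1)=p(\partial)(u\circ\exp)(0)$ for a unique $p$. By invariance, \eqref{Pp} holds for all $g$, and the degree of $p$ is the order of $P$.

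For $h\in\Hg$ we have $u(h\exp x)=\chi(h)^{-1}u(\exp\Ad(h)x)$. So \eqref{Pp} gives
\[
(Pu)(h)=\chi(h)^{-1}\,(\Ad(h)p)(\partial)(u\circ\exp)(0)\,.
\]
On the other hand $(Pu)(h)=\chi'(h)^{-1}(Pu)(1)$. Thus $\Ad(h)p=\chi(h)\chi'(h)^{-1}p$.

The densities on $\X$ form a homogeneous line bundle, say $\Lb_\delta$. The transpose of $P$ is a non-zero differential operator from $\Lb_{\delta/\chi'}$ to $\Lb_{\delta/\chi}$. It commutes with $\G$, because the integral of a density is invariant under translations.

\subsection{\textbf{Proof of Lemma \ref{balls}}}
By homogeneity it is enough to treat the base point. Near it, define $\psi(\exp(x)\Hg)=|x|^2$, where $|\cdot|$ is a Euclidean norm on $\q$. The Hessian of $\psi$ at $g=1$ is given by $B_1(y,y)=2|y|^2$. By continuity, $B_g$ is positive definite for $g$ near $1$. Also $B_{gh}(y,y)=B_g(\Ad(h)y,\Ad(h)y)$ for $h\in\Hg$.

So for small $\varepsilon>0$, the function $\psi$ is strictly convex on the coordinate ball $\{\psi<\varepsilon\}$. The function $(\varepsilon-\psi)^{-1}$ is an exhaustion of this ball. It is strictly convex, because $s\mapsto(\varepsilon-s)^{-1}$ has positive first and second derivatives for $s<\varepsilon$.

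\section{\textbf{Regularization by left translations}}\label{appB}

The facts in this appendix are standard. For a compactly supported continuous function $\rho$ on $\G$, put $\lambda(\rho)=\int_\G\rho(g')\lambda(g')\,d_lg'$, where $d_lg'$ is a left Haar measure. A distribution section $v$ of $\Lb_\chi$ lifts to an $\Hg$-equivariant generalized function on $\G$, and
\[
(\lambda(\rho)v)(g)=\int_\G\rho(g')\,v(g'^{-1}g)\,d_lg'
\]
is a convolution on $\G$. It is smooth if $\rho$ is smooth, and it is supported in $(\supp\rho)(\supp v)$.

Suppose that $\rho$ and $v$ are supported in fixed compact sets, and that $|v(w)|\le\|w\|_{C^l}$ for all test sections $w$. The convolution formula then gives
\begin{equation}\label{convbound}
\sup|\lambda(\rho)v|\le C\,\|\rho\|_{C^l}\,,
\end{equation}
with $C$ independent of $\rho$ and $v$.

\begin{lemma}\label{regularize}
Let $\rho\in C_c^\infty(\g)$ have integral $1$, and set
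\[
S_\varepsilon=\int_\g\rho(Y)\,\lambda(\exp\varepsilon Y)\,dY\,.
\]
Let $v$ be a distribution section supported in a compact set $K$. The following statements hold for small $\varepsilon>0$.
\begin{enumerate}
\item[(a)] $S_\varepsilon v$ is smooth and supported in any prescribed neighborhood of $\supp v$. Moreover, $S_\varepsilon v\to v$ as distributions when $\varepsilon\to0$.
\item[(b)] There is $M\ge0$, depending on $v$ but not on $\rho$, such that $\sup|S_\varepsilon v|=O(\varepsilon^{-M})$.
\item[(c)] If $v\in L^2$, then $\|S_\varepsilon v\|\le C\|v\|$, where $C$ depends only on $K$ and $\rho$.
\item[(d)] Given $N$, one can choose $\rho$ so that $\sup|S_\varepsilon v-v|=O(\varepsilon^N)$ for every smooth $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\varepsilon$ we have $S_\varepsilon=\lambda(\rho_\varepsilon)$, where $\rho_\varepsilon\in C_c^\infty(\G)$ is an approximate identity with $\|\rho_\varepsilon\|_{C^l}=O(\varepsilon^{-l-\dim\G})$. This gives (a). By \eqref{convbound} it also gives (b), with $M=l+\dim\G$, where $l$ is the order of $v$.

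Part (c) holds because the translations by elements near $1$ are uniformly bounded on the square integrable sections supported in $K$.

For (d), choose $\rho$ so that its moments of orders $1,\dots,N-1$ vanish. Then expand the smooth map $Y\mapsto\lambda(\exp Y)v$ at $0$ by Taylor's formula.
\end{proof}

\begin{lemma}\label{parametrix}
Let $l\ge0$ be an integer. There are $a\in\mathcal U(\g)$ and $\rho_1,\rho_2\in C_c^l(\G)$, supported in any prescribed neighborhood of $1$, such that
\[
v=\lambda(a)\lambda(\rho_1)v+\lambda(\rho_2)v
\]
for every distribution section $v$. If sections $w_i$ are supported in one compact set and are uniformly bounded by the $C^l$ norm, then the $\lambda(\rho_s)w_i$ are bounded in $L^2$ for $s=1,2$.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2,\dots$ be a basis of $\g$, and let $a=(\sum_iY_i^2)^N$, with $2N>l+\dim\G$. In the left regular representation, $a$ is an elliptic operator on $\G$ of order $2N$. Near $1$ it has a fundamental solution, which is of class $C^l$ and is smooth away from $1$.

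Let $\rho_1$ be the product of this solution with a cutoff function equal to $1$ near $1$. Then $a\rho_1=\delta_1-\rho_2$, with $\rho_2\in C_c^\infty(\G)$. Applying $\lambda$ gives the identity. The last assertion follows from \eqref{convbound}.
\end{proof}

\end{document}
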